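\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\bH}{\mathbb H}
\newcommand{\bV}{\mathbb V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\renewcommand{\sp}{\mathfrak{sp}}
\newcommand{\G}{\Gamma}
\newcommand{\ee}{\mathbf e}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\nablabar}{\overline{\nabla}}
\newcommand{\deltabar}{\overline{\delta}}
\newcommand{\Ybar}{\overline{Y}}
\newcommand{\Fbar}{\overline{F}}
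\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ranexp}{\R_{\mathrm{an},\exp}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Degeneracy Locus of the Ceresa Normal Function]
{The Degeneracy Locus of the Normal Function of the Ceresa Cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

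\tableofcontents

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g\ge 3$. Embed it in its jacobian and subtract its image under $-1$. The result is the {\em Ceresa cycle} \cite{ceresa}. Its Abel--Jacobi invariant in the intermediate jacobian of the primitive part of $H_3(\Jac C)$ depends only on $C$, and so defines a normal function $\nu$ on the moduli space $\cM_g$.

The intermediate jacobians form a flat family of real tori, so $\nu$ can be differentiated. Its derivative $\nablabar_C\nu$ at $C$ is a complex linear map defined on $T_C\cM_g$. Hain \cite{hain:rank} and Gao and Zhang \cite{gao-zhang} proved that this map is injective for some $C$. Equivalently, the {\em degeneracy locus}
$$
\Sigma_g = \{C \in \cM_g : \rank \nablabar_C\nu < 3g-3\}
$$
is a proper real analytic subvariety of $\cM_g$. Since $\nablabar\nu$ is not holomorphic, their theorem leaves open whether $\nu$ has maximal rank at the general curve in the sense of algebraic geometry, that is, at all points of a Zariski open set. We settle this question in every genus.

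Call an irreducible subvariety of $\cM_g$ {\em Hodge generic} if the jacobian of its very general member has Mumford--Tate group $\GSp_{2g}$.

\begin{bigtheorem}
\label{thm:main}
If $g\ge 4$, then $\nu$ has rank $3g-3$ at every point of a non-empty Zariski open subset of $\cM_g$. More precisely, if $Y$ is a positive dimensional irreducible component of the Zariski closure of $\Sigma_g$, then either $\nu$ is torsion on $Y$ or $Y$ is not Hodge generic.
\end{bigtheorem}

Over this open set, Harris's harmonic volume \cite{harris} is an immersion of Torelli space into a real torus, and the semi-positive $(1,1)$-form that Hain and Reed \cite{hain-reed} attach to $\nu$ is a K\"ahler form. Exceptional families do occur. The hyperelliptic locus is one, and Qiu and Zhang \cite{qiu-zhang} found others in genus 4 and 5.

The bound on the genus is sharp.

\begin{bigtheorem}
\label{thm:genus3}
The degeneracy locus $\Sigma_3$ is Zariski dense in $\cM_3$. The set of its non-hyperelliptic points has real codimension $2$.
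\end{bigtheorem}

Gao and Zhang \cite{gao-zhang,gao-zhang:strata} proved that the union of the positive dimensional analytic germs along which $\nu$ is constant is Zariski closed. Kerr and Tayou \cite{kerr-tayou} proved a related finiteness result for the positive dimensional components of the torsion locus. Both of these sets are contained in $\Sigma_g$. However, a tangent vector killed by $\nablabar\nu$ need not be tangent to such a germ. Theorem~\ref{thm:genus3} shows that the difference can be Zariski dense.

One might hope to study the rank by replacing $\nablabar\nu$ with a holomorphic tensor. The Green--Griffiths invariant $\deltabar(\nu)$ is the class of $\nablabar\nu$ modulo a subbundle, and it is holomorphic. In genus 3, Hain identified it with a meromorphic Teichm\"uller modular form. He suggested that in every genus it should be a Teichm\"uller modular form with values in differential forms. Our last result shows that such a form must have poles. In its statement, $\cV$ is the flat bundle whose fiber is the primitive part of $H_3(\Jac C)(-1)$.

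\begin{bigtheorem}
\label{thm:no-lift}
If $g\ge 3$, then $\deltabar(\nu)$ is not represented by a holomorphic section of $\Gr_F^{-1}\cV\otimes\Omega^1_{\cM_g}$ over $\cM_g$.
\end{bigtheorem}

In genus 3, this corrects an assertion in \cite{hain:rank}. See Remark~\ref{rem:correction}.

The idea of the proof of Theorem~\ref{thm:main} is to separate the algebraic part of $\nablabar\nu$ from its transcendental part. There is an algebraic affine bundle $\cP$ over $\cM_g$, a closed subvariety $\cD$ of $\cP$, and a real analytic section $\ee_\R$ of $\cP$ that meets $\cD$ exactly over $\Sigma_g$. We complexify this section over the product of $\cM_g$ with its complex conjugate and apply an Ax--Schanuel inequality there. This shows that a Zariski dense part of the intersection cannot exceed its expected dimension. We then prove that $\cD$ has codimension at least $3g-3$ when $g\ge 4$, so that the expected dimension is at most 0. The argument does not use the theorem of Hain and Gao--Zhang, and so gives another proof of it.

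The Ax--Schanuel inequality that we use is due to Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{bcfn}; see also \cite{bakker-tsimerman}. Ax--Schanuel theorems were first applied to the Ceresa cycle, on $\cM_g$ itself, in \cite{gao-zhang,kerr-tayou}. The prototype of our dimension estimate is the finiteness of the set of critical points of the Betti map of a non-torsion section of a non-isotrivial elliptic surface, proved by Corvaja, Demeio, Masser and Zannier \cite{cdmz} and by Ulmer and Urz\'ua \cite{ulmer-urzua}. The bound on the codimension of $\cD$ uses Harris's variational formula \cite{harris} and the adjoint forms of Collino and Pirola \cite{collino-pirola}.

The method has limits. It does not give equations for the open set in Theorem~\ref{thm:main}. Nor does it address the sign of the Beilinson--Bloch height of the Ceresa cycle or the finiteness of the set of isolated torsion points of $\nu$.

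\subsection{Overview}

Part~\ref{part:prelims} introduces $\cP$ and $\ee_\R$ and recalls the Ax--Schanuel inequality. In Part~\ref{part:anf} we prove the dimension estimate, Theorem~\ref{thm:dimension}, for all admissible normal functions with large monodromy. Part~\ref{part:ceresa} contains the infinitesimal computations for the Ceresa cycle and the proof of Theorem~\ref{thm:no-lift}. Theorem~\ref{thm:genus3} is proved in Part~\ref{part:genus3} and Theorem~\ref{thm:main} in Part~\ref{part:higher}.

\subsection{Conventions}

Varieties are over $\C$. In the proofs we replace the stack $\cM_g$ by its finite \'etale cover $S$ that parameterizes curves with a symplectic level 3 structure. This is a smooth connected quasi-projective variety. Variations of mixed Hodge structure are assumed to have unipotent local monodromy at infinity. This holds for the variations that we consider over subvarieties of $S$.

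\part{Preliminaries}
\label{part:prelims}

\section{The derivative of a normal function}
\label{sec:derivative}

Let $\bV$ be a polarized variation of Hodge structure of weight $-1$ over a smooth connected quasi-projective variety $Y$. An admissible normal function $\nu$ is the same as an extension
$$
0 \to \bV \to \bE \overset{\epsilon}{\longrightarrow} \Z \to 0
$$
of admissible variations of mixed Hodge structure. (See \cite{hain:rank} for background.) The associated flat bundles $\cV$ and $\cE$ are algebraic with regular singularities, and their Hodge filtrations are algebraic. By Griffiths transversality, the connection $\nabla$ induces a map of vector bundles
$$
\nablabar : \Gr_F^0\cE \to \Gr_F^{-1}\cV\otimes\Omega^1_Y.
$$

\begin{definition}
Let $\cP\to Y$ be the subvariety $\epsilon=1$ of the total space of $\Gr_F^0\cE$. Its fiber $P_s$ over $s$ is an affine space under $\Gr_F^0V_s$.
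\end{definition}

Since $V_s$ has weight $-1$, we have $V_{s,\C}=F^0V_s\oplus\Fbar^0V_s$, where $\Fbar$ is the conjugate of the Hodge filtration. So there is exactly one element
$$
\ee_\R(s)\in F^0E_s\cap\Fbar^0E_s \quad\text{with}\quad \epsilon(\ee_\R(s))=1.
$$
It is real and depends real analytically on $s$. We also denote its class in $P_s$ by $\ee_\R(s)$.

If $\ee_\Z$ is a local integral lift of $1$, then $\nu_\R=\ee_\Z-\ee_\R$ is a lift of $\nu$ to $\bV_\R$. The {\em canonical derivative} $\nablabar\nu$ of \cite{hain:rank} is the $(1,0)$ part of $\nabla\nu_\R$, reduced mod $F^0$. Thus
\begin{equation}
\label{eqn:derivative}
\nablabar_s\nu = -\nablabar\ee_\R(s) : T_sY \to \Gr_F^{-1}V_s.
\end{equation}
Its rank is the {\em rank} of $\nu$ at $s$. The right hand side is algebraic in the point $\ee_\R(s)$ of $\cP$. The {\em Green--Griffiths invariant} $\deltabar(\nu)$ is the class of $-\nablabar e$ modulo $\nablabar\Gr_F^0\cV$, where $e$ is any local section of $\cP$.

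For a closed subvariety $\cD$ of $\cP$, set
$$
Y(\cD)=\{s\in Y : \ee_\R(s)\in\cD\}.
$$

\begin{lemma}
\label{lem:cells}
The set $Y(\cD)$ is a finite union of connected real analytic submanifolds of $Y$.
\end{lemma}

\begin{proof}
Choose a normal crossings compactification of $Y$. Cover it by finitely many polydisks, each relatively compact in a coordinate chart over which the canonical extension of $\cE$ has an algebraic frame. Cover the intersection of each polydisk with $Y$ by finitely many products of sectors and disks. On each of these, a basis of $\bE_\Z$ is expressed in the frame by a matrix of the form $h(t)\exp(\sum N_j\log t_j)$, where $h$ is holomorphic near the closed polydisk and the $N_j$ are commuting nilpotent matrices \cite{deligne:ode}. This matrix is definable in the o-minimal structure $\Ranexp$.

The vector $\ee_\R$ is obtained from this basis and the Hodge filtration by real linear algebra. So it is definable, and therefore $Y(\cD)$ is definable. The result follows from analytic cell decomposition in $\Ranexp$ \cite{vdd-miller}.
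\end{proof}

\section{The Ax--Schanuel inequality}

The following result is a form of \cite[Thm.~A]{bcfn}. Since the argument is short in the case that we need, we include it.

\begin{proposition}
\label{prop:ax}
Let $\G$ be a connected linear algebraic group whose Lie algebra satisfies $\g=[\g,\g]$. Let $\Pi\to Z$ be a principal $\G$-bundle over a smooth connected variety, with a flat algebraic principal connection. Suppose that $\cL$ is a horizontal leaf that is Zariski dense in $\Pi$. If $W$ is a connected complex submanifold of $\cL$ whose image is Zariski dense in $Z$, then the Zariski closure $\cX$ of $W$ satisfies
$$
\dim\cX\ge\dim\G+\dim W.
$$
\end{proposition}

\begin{proof}
Let $\G$ act on the left and let $\omega:T\Pi\to\g$ be the connection form. The variety $\cX$ is irreducible. Let $\cX^o$ be the dense Zariski open set of smooth points at which $\cX\to Z$ is a submersion and $\omega|_{T\cX}$ attains its maximal rank $r$. Choose $y\in W\cap\cX^o$ and a local flat section $\sigma$ through $y$. Write the points of $\Pi$ near $y$ as $h\cdot\sigma(z)$. Then $\omega=dh\,h^{-1}$, and $h=1$ on a neighbourhood of $y$ in $W$.

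By the constant rank theorem, $h$ maps a neighbourhood $O$ of $y$ in $\cX^o$ submersively onto an $r$-dimensional submanifold $R$ of $\G$. For $y'\in O$, the subspace
$$
\omega(T_{y'}\cX)=(T_{h(y')}R)\,h(y')^{-1}
$$
of $\g$ depends only on $h(y')$. The morphism $y'\mapsto\omega(T_{y'}\cX)$ from $\cX^o$ to a Grassmannian is therefore constant on an open subset of $W$. That subset is Zariski dense in $\cX$, so the morphism is constant. Denote its value by $\fk$. Then $R$ is an integral manifold of the right invariant distribution defined by $\fk$. It follows that $\fk$ is a subalgebra and that, after shrinking $O$, the manifold $R$ lies in the corresponding connected subgroup. Let $\G'$ be the Zariski closure of this subgroup.

The image of $O$ in $\G'\backslash\Pi$ is an open subset of the image of $\sigma$. So the closure of the image of $\cX$ has dimension $\dim Z$ and contains the image of $\cL$. Since $\cL$ is Zariski dense, $\G'=\G$. A Lie subalgebra has the same derived algebra as its algebraic hull \cite[Cor.~7.9]{borel}. Thus $\g=[\g,\g]=[\fk,\fk]\subseteq\fk$, and $r=\dim\G$. The inequality follows because $\omega$ vanishes on $T_yW$.
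\end{proof}

\part{Admissible normal functions}
\label{part:anf}

\section{A dimension estimate}

We keep the notation of Section~\ref{sec:derivative}. Set $d=\dim Y$ and suppose that $d\ge 1$. Denote the complex fibers of $\bE$ and $\bV$ over a base point by $E$ and $V$. Let $G\subseteq\GL(E)$ be the identity component of the Zariski closure of the monodromy group. We regard $V$ as a subgroup of $\GL(E)$ by letting $v\in V$ act as $y\mapsto y+\epsilon(y)v$.

\begin{definition}
\label{def:large}
The normal function $\nu$ has {\em large monodromy} if
\begin{enumerate}[(a)]
\item $V$ is an irreducible $G$-module,
\item $G$ contains $V$,
\item the Hodge filtration of $\bV$ is not flat along any analytic curve in $Y$.
\end{enumerate}
\end{definition}

Since $V$ has even dimension, (a) implies that $G$ acts non-trivially on it.

\begin{theorem}
\label{thm:dimension}
Suppose that $\nu$ has large monodromy. Let $\cD$ be a closed subvariety of $\cP$ that meets every fiber $P_s$ in codimension $\ge c$. If $M\subseteq Y(\cD)$ is a connected real analytic submanifold that is Zariski dense in $Y$, then
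$$
\dim_\R M\le 2(d-c).
$$
\end{theorem}

\begin{corollary}
\label{cor:not-dense}
If, in addition, $c\ge d$, then $Y(\cD)$ is not Zariski dense in $Y$.
\end{corollary}

\begin{proof}
Otherwise one of the finitely many submanifolds in Lemma~\ref{lem:cells} would be Zariski dense. It would then have positive dimension, contrary to the theorem.
\end{proof}

The rest of this section is devoted to the proof of Theorem~\ref{thm:dimension}.

\subsection{The conjugate variation}

Let $\Ybar$ be the complex conjugate variety of $Y$. It has the same underlying topological space as $Y$. The local system $\bE_\Z$, with the filtration $\Fbar$, is a variation of mixed Hodge structure $\overline{\bE}$ over $\Ybar$. Its flat bundle $\overline{\cE}$ and its Hodge filtration are obtained from those of $\bE$ by base change along complex conjugation. They are therefore algebraic, and the connection is regular. We likewise have $\overline{\bV}$, $\overline{\cP}$ and $\overline{\cD}$. Since $\ee_\R(s)$ is real, its class in $\overline{P}_s$ lies in $\overline{\cD}$ whenever $s\in Y(\cD)$.

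Embed $M$ diagonally in $Y\times\Ybar$ and let $Z$ be its Zariski closure. It is irreducible and dominates both factors. Choose a point $x\in M$ at which $Z$ is smooth, and use it as the base point. The diagonal is totally real. So near $x$ the manifold $M$ has a complexification $M_\C$, which is a connected complex submanifold of $Z$ with
$$
\dim_\C M_\C=\dim_\R M.
$$
A holomorphic function on $M_\C$ that vanishes on $M\cap M_\C$ is zero. Since every open subset of $M$ is Zariski dense in $Z$, so is $M_\C$.

Replace $Z$ by a connected finite \'etale cover of its smooth locus, chosen so that the Zariski closure $\G$ of the monodromy group of $p_1^\ast\bE\oplus p_2^\ast\overline{\bE}$ is connected. Here $p_1:Z\to Y$ and $p_2:Z\to\Ybar$ are the projections. Shrink $M_\C$ and lift it to the cover. A dominant morphism of smooth connected varieties induces a map of fundamental groups whose image has finite index. So $\G$ is a subgroup of $G\times G$ that surjects onto both factors. Set
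$$
K=\G\cap(V\times V).
$$

\begin{lemma}
\label{lem:dichotomy}
The Lie algebra of $\G$ is perfect, and one of the following holds:
\begin{enumerate}[(i)]
\item $K=V\times V$;
\item $\dim Z=d$, and $K$ is the graph of an isomorphism $u:V\to V$ that extends to a flat isomorphism $p_1^\ast\cV\to p_2^\ast\overline{\cV}$ respecting the Hodge filtrations.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $\G/K$ is the algebraic monodromy group of the polarizable variation $p_1^\ast\bV\oplus p_2^\ast\overline{\bV}$. It is therefore semisimple \cite[4.2.9]{deligne:hodge2}. So the quotient of $G$ by the image of $K$ under either projection is semisimple. Since $V$ is a normal unipotent subgroup of $G$, it follows that $K$ surjects onto both copies of $V$.

Both copies are non-trivial irreducible $\G$-modules and $K$ is a submodule of their sum. Thus $K$ is either the whole sum or the graph of a $\G$-equivariant isomorphism $u$. In both cases $[\G,K]=K$, which gives the first assertion.

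Suppose that $K$ is the graph of $u$. By Schur's Lemma, $u$ spans the space of flat sections of $\Hom(p_1^\ast\cV,p_2^\ast\overline{\cV})$. By the theorem of the fixed part \cite[Thm.~7.22]{schmid}, this line is a sub Hodge structure of each fiber. As it has weight 0, it has type $(0,0)$. So $u$ respects the Hodge filtrations. In particular, the Hodge filtration of $p_2^\ast\overline{\bV}$ is flat along the fibers of $p_1$. The restriction of $p_2$ to each of these fibers is quasi-finite. So they are finite by Definition~\ref{def:large}(c), and $\dim Z=d$.
\end{proof}

\subsection{Frames}

A {\em frame} at a point of $Z$ that lies over $(s,t)\in Y\times\Ybar$ is a pair of linear isomorphisms
$$
\phi:E_{s,\C}\to E,\qquad \psi:E_{t,\C}\to E.
$$
The bundle of frames has a flat algebraic connection. Let $\cL$ be the leaf through the identity frame at $x$ and set $\Pi=\G\cdot\cL$.

This is an algebraic principal $\G$-bundle. Indeed, $\G$ is the stabilizer of a line in a tensor construction on $E\oplus E$. The corresponding flat line subbundle is algebraic by regularity \cite{deligne:ode}, and $\Pi$ consists of the frames that take it to this line. The leaf $\cL$ meets each fiber of $\Pi$ in an orbit of the monodromy group, so it is Zariski dense in $\Pi$. Every frame in $\Pi$ is compatible with $\epsilon$.

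Let $\Pi^o$ be the Zariski open subset of $\Pi$ on which
\begin{equation}
\label{eqn:transverse}
V=\phi(F^0V_s)\oplus\psi(\Fbar^0V_t).
\end{equation}
It contains the identity frame and is stable under $K$. For a frame in $\Pi^o$, there is a unique vector
$$
e\in\phi(F^0E_s)\cap\psi(\Fbar^0E_t)\quad\text{with}\quad\epsilon(e)=1.
$$
The classes of $\phi^{-1}(e)$ and $\psi^{-1}(e)$ define morphisms
$$
a:\Pi^o\to\cP,\qquad b:\Pi^o\to\overline{\cP}.
$$
Set $\Xi=a^{-1}(\cD)\cap b^{-1}(\overline{\cD})$.

\begin{lemma}
\label{lem:codim}
The codimension of $\Xi$ in $\Pi^o$ is at least $2c$ in case (i) of Lemma~\ref{lem:dichotomy}, and at least $c$ in case (ii).
\end{lemma}

\begin{proof}
Since $K$ acts freely on $\Pi^o$, it suffices to prove these bounds in each $K$-orbit. Fix $(\phi,\psi)\in\Pi^o$ and act on it by $(v,v')\in K$. The vector $e$ is replaced by
$$
e+f+v=e+f'+v',
$$
where $f\in\phi(F^0V_s)$ and $f'\in\psi(\Fbar^0V_t)$ are determined, via (\ref{eqn:transverse}), by
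$$
f-f'=v'-v.
$$
So $a$ is translated by the class of $\phi^{-1}(f)$ and $b$ by the class of $\psi^{-1}(f')$.

In case (i), every pair $(f,f')$ occurs. Thus $(a,b)$ restricts to a surjective affine map from the orbit to $P_s\times\overline{P}_t$, and the first bound follows.

In case (ii), the flat isomorphism of Lemma~\ref{lem:dichotomy} is $\psi^{-1}u\phi$, as $u$ is $\G$-equivariant. Therefore $u$ maps $\phi(F^0V_s)$ onto $\psi(\Fbar^0V_t)$. If $v\in\phi(F^0V_s)$ and $v'=u(v)$, then $f=-v$. So $a$ restricts to a surjective affine map from the orbit to $P_s$, and the second bound follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dimension}}

Let $W\subseteq\cL$ be the lift of $M_\C$ through the identity frame. After shrinking $M_\C$, we may assume that $W\subseteq\Pi^o$. Over a point $s$ of $M$, the two components of the frame in $W$ are equal, as both are given by parallel transport in $\bE$. So $\phi^{-1}(e)=\psi^{-1}(e)=\ee_\R(s)$, and the frame lies in $\Xi$. Since $M_\C$ is the complexification of $M$, all of $W$ lies in $\Xi$. Proposition~\ref{prop:ax} now gives
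$$
\dim\G+\dim_\R M\le\dim\Xi=\dim\G+\dim Z-\codim\Xi.
$$
In case (i), we have $\dim Z\le 2d$, so $\dim_\R M\le 2d-2c$. In case (ii), we obtain $0\le\dim_\R M\le d-c$, which implies the same bound. \qed

\part{The Ceresa cycle}
\label{part:ceresa}

\section{The normal function of the Ceresa cycle}

From now on $g\ge 3$. Let $\bH$ be the variation over $S$ with fiber $H=H_1(C)$ and let $\theta\in\Lambda^2\bH$ be the polarization. We take
$$
\bV=(\Lambda^3\bH/\theta\cdot\bH)(-1)
$$
and let $\nu$ be the normal function of the Ceresa cycle. It is admissible, it is not torsion, and it vanishes on the hyperelliptic locus \cite{ceresa,hain:rank}. Set
$$
\cD=\{e\in\cP : \nablabar e \text{ is not injective}\}.
$$
This is a closed subvariety of $\cP$. Denote its fiber over $C$ by $D_C$. By (\ref{eqn:derivative}), the inverse image of $\Sigma_g$ in $S$ is $S(\cD)$. When we restrict $\nu$ to a subvariety $Y$ of $S$, we use the restriction of this same $\cD$, so that $Y(\cD)=Y\cap S(\cD)$.

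\subsection{Monodromy}

\begin{lemma}
\label{lem:large}
Let $Y$ be a smooth connected locally closed subvariety of $S$ of positive dimension. If $Y$ is Hodge generic and $\nu|_Y$ is not torsion, then $\nu|_Y$ has large monodromy.
\end{lemma}

\begin{proof}
Since $V$ is a faithful $\sp(H)$-module, the Hodge filtration of $\bV$ locally determines that of $\bH$. So condition (c) follows from the Torelli Theorem.

The connected algebraic monodromy group of $\bH|_Y$ is normal in $\Sp(H)$ by \cite[Thm.~1]{andre}. It is non-trivial, as the period map is not constant. It is therefore $\Sp(H)$, which proves (a).

It follows that $G\cap V$ is $V$ or $0$. In the second case $G$ is semisimple. Then, over a finite cover of $Y$, the flat sections of $\bE_\Q$ form a line that maps isomorphically onto $\Q$. By the theorem of the fixed part for admissible variations \cite{steenbrink-zucker}, this line has type $(0,0)$, which means that $\nu|_Y$ is torsion. This proves (b).
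\end{proof}

\subsection{Linear algebra}

Set $A=\Gr_F^{-1}H$ and $B=\Gr_F^0H$. We identify $B$ with $H^0(\Omega^1_C)$ and $A$ with its dual. The derivative of the period map takes $v\in T_CS=H^1(T_C)$ to a symmetric map $N=N_v:B\to A$. We call its rank the {\em rank of $v$}. When $C$ is not hyperelliptic, Noether's Theorem implies that $N_v\neq0$ for all $v\neq0$. The map
$$
\nablabar_v:\Gr_F^0V\to\Gr_F^{-1}V
$$
is induced by the action of $N$ on $\Lambda^3(A\oplus B)$ as a derivation.

\begin{lemma}
\label{lem:rho}
If $N:B\to A$ is symmetric of rank $r$ and $m=g-r$, then the induced map $\Gr_F^0V\to\Gr_F^{-1}V$ has rank
$$
\rho(r)=rm^2+r(r-1)m+\tfrac12r^2(r-1)-r.
$$
The function $\rho$ is non-decreasing. When $r=g$, the map is an isomorphism.
\end{lemma}

\begin{proof}
Write $A=A'\oplus A''$ and $B=B'\oplus B''$, where $N$ kills $B''$ and maps $B'$ isomorphically onto $A'$. The map $A\otimes\Lambda^2B\to\Lambda^2A\otimes B$ is a direct sum of maps, of which the non-zero ones are among
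\begin{align*}
B'\otimes A''\otimes B'' &\to A'\otimes A''\otimes B'', &
\Lambda^2B'\otimes A'' &\to A'\otimes B'\otimes A'',\\
A'\otimes B'\otimes B'' &\to \Lambda^2A'\otimes B'', &
A'\otimes\Lambda^2B' &\to \Lambda^2A'\otimes B'.
\end{align*}
The first is bijective, the second is injective and the third is surjective. The fourth is bijective, since it is the lowering operator from weight $1$ to weight $-1$ in the $\mathfrak{sl}_2$-module $\Lambda^3(A'\oplus B')$. Their ranks are $rm^2$, $\binom r2m$, $\binom r2m$ and $r\binom r2$.

As an $\sp(H)$-module, $\Lambda^3H$ is $V\oplus H$, and the summand $H$ contributes $r$ to the rank. This gives the formula and the last assertion. Monotonicity holds because a symmetric map of rank $r-1$ is a limit of symmetric maps of rank $r$.
\end{proof}

\section{Critical tangent vectors}

\begin{definition}
A non-zero vector $v\in T_CS$ is {\em critical} if $\nablabar_ve=0$ for some $e\in P_C$. Denote the set of critical points of rank $r$ in $\P(T_CS)$ by $X_r$.
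\end{definition}

The linear part of the affine map $e\mapsto\nablabar_ve$ has rank $\rho(r)$ for all $v$ of rank $r$. So $X_r$ is Zariski closed in the locus of points of rank $r$. For each $v\in X_r$, the solutions of $\nablabar_ve=0$ form an affine subspace of $P_C$ of codimension $\rho(r)$. The union of these subspaces is $D_C$. Consequently,
\begin{equation}
\label{eqn:codim}
\codim(D_C,P_C)\ge\min_{X_r\neq\emptyset}\big(\rho(r)-\dim X_r\big).
\end{equation}
Since $\rho(r)$ is small when $r$ is small, we need to show that few vectors of small rank are critical.

\subsection{Harris's formula}

Represent $v$ by a smooth Beltrami differential, also denoted $v$. Identify $A$ with the space $\overline B$ of antiholomorphic forms. For $\omega\in B$, the Hodge decomposition of the $(0,1)$-form $v\omega$ is
$$
v\omega=N\omega+\delbar f_\omega.
$$
The function $f_\omega$ is determined up to a constant. We choose it to depend linearly on $\omega$. Note that $\omega\wedge v\omega'=\omega'\wedge v\omega$ and that
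$$
\int_C\omega\wedge N\omega'=\int_C\omega\wedge v\omega'=\int_C\omega'\wedge N\omega.
$$

The dual of $\Gr_F^{-1}V$ is the space of {\em primitive} elements of $\Lambda^2B\otimes\overline B$. These are the elements killed by contraction with the intersection form. For a primitive element $t=\sum\omega\wedge\omega'\wedge\overline\eta$, set
$$
I_v(t)=\sum\int_C(f_\omega\omega'-f_{\omega'}\omega)\wedge\overline\eta.
$$
Primitivity implies that this does not depend on the choice of constants.

\begin{proposition}[Harris \cite{harris}]
\label{prop:harris}
The functional $t\mapsto\langle\nablabar_v\nu,t\rangle$ is a non-zero constant multiple of $I_v$.
\end{proposition}

\begin{proof}
Let $C_z$ be the surface $C$ with the complex structure whose $(1,0)$-forms are the $\sigma+zv\sigma$, where $\sigma$ has type $(1,0)$ on $C$. Fix a base point. The Abel--Jacobi maps $\mu_z$ take values in the fixed torus $H_\R/H_\Z$. The pullback along $\mu_z$ of the invariant form with class $\alpha\in H^1(C)$ is the harmonic representative $\alpha_z$ of $\alpha$ on $C_z$. Let $\dot\mu$ be the value of $\del\mu_z/\del z$ at $z=0$. Then $d\big(\alpha(\dot\mu)\big)$ is the value of $\del\alpha_z/\del z$ at $z=0$.

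Take $\alpha=\omega\in B$ and write $\alpha_z$ as the sum of a holomorphic and an antiholomorphic form on $C_z$. The second summand vanishes at $z=0$. So the $(0,1)$ part of $\del\alpha_z/\del z$ at $z=0$ is $v\omega$ plus an antiholomorphic form. Thus $\omega(\dot\mu)=f_\omega$ up to a constant. The value of $\del\alpha_z/\del\bar z$ at $z=0$ is harmonic and exact, hence zero. By conjugation, $\overline\eta(\dot\mu)$ is constant for all $\overline\eta\in\overline B$.

The value of $\nu_\R$ on $t$ is the integral of the invariant 3-form $t$ over a chain that bounds the Ceresa cycle. The involution $-1$ acts on $t$ as $-1$. So the derivative of this integral is $\pm2\int_C\mu_0^\ast(\iota_{\dot\mu}t)$, which is $\pm2I_v(t)$.
\end{proof}

\begin{corollary}
\label{cor:critical}
If $v$ is critical, then $I_v(t)=0$ for all primitive $t$ that satisfy $Nt=0$.
\end{corollary}

\begin{proof}
If $\nablabar_ve=0$, then $\nablabar_v\nu=\nablabar_v(e-\ee_\R)$ lies in $\nablabar_v\Gr_F^0V$. The transpose of $\nablabar_v$ is $\pm N$.
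\end{proof}

\subsection{Two obstructions}

The first obstruction is the adjoint construction of Collino and Pirola \cite{collino-pirola}.

\begin{lemma}
\label{lem:adjoint}
Suppose that $v$ is critical and that $\omega_1,\omega_2\in\ker N$ are linearly independent. If $D$ is their divisor of common zeros, then $v$ annihilates $H^0(\Omega_C^{\otimes2}(-D))$.
\end{lemma}

\begin{proof}
Set $f_j=f_{\omega_j}$. Since $\delbar f_j=v\omega_j$, the form $\beta=f_1\omega_2-f_2\omega_1$ is holomorphic. If $\eta\in B$ is orthogonal to $\omega_1$ and $\omega_2$, then $\omega_1\wedge\omega_2\wedge\overline\eta$ is primitive and is killed by $N$. By Corollary~\ref{cor:critical}, $\beta$ is orthogonal to every such $\eta$. It therefore lies in the span of $\omega_1$ and $\omega_2$. After adding constants to $f_1$ and $f_2$, we may assume that $\beta=0$.

Then $\xi=f_1/\omega_1=f_2/\omega_2$ is a smooth section of $T_C(D)$ with $\delbar\xi=v$. So $vq=\delbar(\xi q)$ is exact for all $q\in H^0(\Omega_C^{\otimes2}(-D))$.
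\end{proof}

The second applies to sums of Schiffer variations. Let $p_1,\dots,p_r$ be distinct points of $C$ with local coordinates $z_j$. Let $\chi_j$ be a cutoff function that equals 1 near $p_j$ and is supported in the coordinate disk. We take the supports to be disjoint. For non-zero constants $c_j$, set
\begin{equation}
\label{eqn:schiffer}
\xi=\sum_j\frac{c_j\chi_j}{z_j}\frac{\del}{\del z_j},\qquad v=\sum_j\frac{c_j\delbar\chi_j}{z_j}\frac{\del}{\del z_j}.
\end{equation}
If $\omega\in B$ vanishes at each $p_j$, then $N\omega=0$, and we take $f_\omega=\xi\omega$.

\begin{lemma}
\label{lem:schiffer}
Suppose that $\omega,\sigma\in B$ have expansions $\omega=(w_jz_j+\cdots)dz_j$ and $\sigma=(s_j+\cdots)dz_j$ at each $p_j$. Then
$$
\int_C\sigma\wedge N\sigma=\kappa\sum_jc_js_j^2,\qquad
\int_C(f_\omega\sigma-f_\sigma\omega)\wedge N\sigma=\frac\kappa2\sum_jc_j^2w_js_j^2,
$$
where $\kappa=2\pi i$.
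\end{lemma}

\begin{proof}
Cauchy's formula gives $\int h(z)z^{-1}dz\wedge\delbar\chi=\kappa h(0)$ for all holomorphic functions $h$ and all cutoff functions $\chi$. This proves the first identity.

For the second, substitute $N\sigma=v\sigma-\delbar f_\sigma$. By Stokes' Theorem, $\int f_\sigma\omega\wedge\delbar f_\sigma=0$ and
$$
-\int_Cf_\omega\sigma\wedge\delbar f_\sigma=\int_Cf_\sigma\sigma\wedge\delbar f_\omega=\int_Cf_\sigma\omega\wedge v\sigma.
$$
So the second integral equals $\int f_\omega\sigma\wedge v\sigma$. Since $\chi_j\delbar\chi_j=\frac12\delbar(\chi_j^2)$, the identity follows from Cauchy's formula applied to the cutoff functions $\chi_j^2$.
\end{proof}

\begin{proposition}
\label{prop:rank1}
If $C$ is not hyperelliptic, then no vector of rank 1 is critical.
\end{proposition}

\begin{proof}
Suppose that $v$ is critical of rank 1. Then $\ker N$ is a hyperplane in $B$. Since the canonical system is very ample, the base divisor of this hyperplane has degree at most 1. Lemma~\ref{lem:adjoint}, applied to two general elements of $\ker N$, implies that the base divisor is a point $p$ and that $v$ is a Schiffer variation at $p$. So we may take $v$ as in (\ref{eqn:schiffer}), with $r=1$.

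Choose $\omega\in B$ with a simple zero at $p$, and $\sigma\in B$ with $\sigma(p)\neq0$. Since $g\ge3$, we can also choose a non-zero $\omega'\in\ker N$ orthogonal to $\omega$. Set
$$
t=\omega\wedge\sigma\wedge N\sigma-\lambda\,\omega\wedge\omega'\wedge\overline{\omega'},
\qquad
\lambda=\frac{\int\sigma\wedge N\sigma}{\int\omega'\wedge\overline{\omega'}}.
$$
Since $\int\omega\wedge N\sigma=\int\sigma\wedge N\omega=0$, this element is primitive. It is killed by $N$. Its second term does not contribute to $I_v(t)$, as $f_\omega\omega'=f_{\omega'}\omega$. By Lemma~\ref{lem:schiffer}, the first term contributes $\kappa c_1^2w_1s_1^2/2\neq0$. This contradicts Corollary~\ref{cor:critical}.
\end{proof}

\section{Proof of Theorem~\ref{thm:no-lift}}

The obstruction comes from a fact about arbitrary normal functions.

\begin{proposition}
\label{prop:split}
Let $\nu$ be a normal function associated to a polarized variation of weight $-1$ over a smooth projective curve $T$. If $\cP\to T$ has a holomorphic section, then $\nabla\nu_\R=0$.
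\end{proposition}

\begin{proof}
Let $z$ be a local coordinate. Set $\alpha=\nabla_{\del/\del z}\ee_\R$ and $N=\nablabar_{\del/\del z}$. Since $\ee_\R$ is a real section of the holomorphic subbundle $F^0\cE$, we have $\alpha\in F^{-1}V$ and $\overline\alpha=\nabla_{\del/\del\bar z}\ee_\R\in F^0V$. So $\alpha$ has Hodge type $(-1,0)$.

Let $e$ be a holomorphic section of $\cP$. Then $f=\ee_\R-e$ is a smooth section of $\Gr_F^0\cV$. In the graded quotients of the Hodge filtration we have
$$
\del f/\del\bar z=\overline\alpha,\qquad \alpha=Ne+Nf.
$$
The polarization $Q$ induces a holomorphic pairing of $\Gr_F^{-1}\cV$ with $\Gr_F^0\cV$. Since $Q$ is flat, skew symmetric and zero on $F^0\cV\otimes F^0\cV$, the form $Q(Nf_1,f_2)$ is symmetric in $f_1$ and $f_2$. The 1-form
$$
\tau=\big(Q(Ne,f)+\tfrac12Q(Nf,f)\big)dz
$$
does not depend on the coordinate. Since $N$ and $e$ are holomorphic,
$$
d\tau=Q(Ne+Nf,\overline\alpha)\,d\bar z\wedge dz=Q(\alpha,\overline\alpha)\,d\bar z\wedge dz.
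$$
By the Hodge--Riemann relations, this 2-form has constant sign and vanishes only where $\alpha$ does. Its integral over $T$ is zero. So $\alpha=0$.
\end{proof}

We now prove Theorem~\ref{thm:no-lift}. Every curve $C$, hyperelliptic or not, has a tangent vector of rank $g$. For example, one can take a sum of Schiffer variations at $g$ general points. By Lemma~\ref{lem:rho}, the bundle map
$$
\nablabar:\Gr_F^0\cV\to\Gr_F^{-1}\cV\otimes\Omega^1_S
$$
is therefore injective on every fiber. It follows that a holomorphic representative of $\deltabar(\nu)$ over $S$ equals $-\nablabar e$ for a unique holomorphic section $e$ of $\cP$.

Since $g\ge3$, the boundary of the Satake compactification of $S$ has codimension at least 2. So there is a non-constant map $T\to S$ from a smooth projective curve. If $e$ exists, then $\nabla\nu_\R$ vanishes on $T$ by Proposition~\ref{prop:split}. But the 2-form $Q(\nabla\nu_\R,\nabla\nu_\R)$ represents a non-zero multiple of the first Chern class of the Hodge bundle, by a theorem of Morita; see \cite{hain-reed}. This class has positive degree on $T$, which is a contradiction. \qed

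\begin{remark}
\label{rem:correction}
In genus 3, the invariant $\deltabar(\nu)$ has a natural holomorphic representative on the complement of the hyperelliptic locus. In the preprint version of \cite{hain:rank} that we have used, the first lemma of \S10 asserts that it extends to a holomorphic section of $\Gr_F^{-1}\cV\otimes\Omega^1_{\cM_3}$. By Theorem~\ref{thm:no-lift}, it does not. This does not affect the identification of $\deltabar(\nu)$ with a multiple of $\chi_{4,0,-1}$ away from the hyperelliptic locus, which also follows from the theorem of Collino and Pirola. We make no use of that lemma.
\end{remark}

\part{The Ceresa cycle in genus 3}
\label{part:genus3}

\section{Proof of Theorem~\ref{thm:genus3}}

In this section $g=3$, and $S'$ denotes the complement in $S$ of the hyperelliptic locus. At a point $C$ of $S'$ there are natural isomorphisms \cite[\S8]{hain:rank}
\begin{equation}
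\label{eqn:genus3}
T_CS\cong S^2A,\quad \Gr_F^0V\cong S^2A\otimes\det B,\quad \Gr_F^{-1}V\cong S^2B\otimes\det A.
\end{equation}
Under them, $\nablabar_C\nu$ becomes a symmetric bilinear form on $S^2A$, that is, an element of $S^2S^2B\otimes\det A$. Collino and Pirola proved that its image in $S^4B\otimes\det A$ is an equation of the canonical model of $C$. (See \cite[Thm.~4.2.4]{collino-pirola} and \cite[\S8]{hain:rank}.)

\begin{lemma}
\label{lem:proper}
If $C\in S'$, then $D_C\neq P_C$.
\end{lemma}

\begin{proof}
By (\ref{eqn:genus3}), the map $\nablabar:\Gr_F^0V\otimes T_CS\to\Gr_F^{-1}V$ is a non-zero $\SL(A)$-invariant trilinear form on $S^2A$. Up to a scalar there is only one such form, the polarization of the determinant of a symmetric $3\times3$ matrix. So if $f\in\Gr_F^0V$ corresponds to the identity matrix, then $\nablabar f$ is a non-zero multiple of the non-degenerate form
$$
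(v,v')\mapsto\tr(v)\tr(v')-\tr(vv').
$$
For each $e\in P_C$, the map $\nablabar(e+\lambda f)$ is therefore injective when $|\lambda|$ is large.
\end{proof}

\begin{lemma}
\label{lem:hypersurface}
If $Y$ is a smooth connected locally closed subvariety of $S'$ of dimension at least 5, then $\nu|_Y$ has large monodromy.
\end{lemma}

\begin{proof}
Let $\m\subseteq\sp(H)$ be the Lie algebra of the algebraic monodromy group of $\bH|_Y$. It is semisimple. By the theorem of the fixed part, it is a sub Hodge structure of $\sp(H)$ and contains $N_v$ for all $v\in T_CY$. So $\dim\m^{-1,1}\ge5$ and $\dim\m\ge11$. The only proper semisimple subalgebra of $\sp_6(\C)$ of dimension at least 11 is $\sp_4\times\sp_2$, for which $\dim\m^{-1,1}\le3+1$. Thus $\m=\sp(H)$, and $Y$ is Hodge generic.

If $\nu|_Y$ were torsion, then $\nablabar_C\nu$ would have rank at most 1 for $C\in Y$. Its image in $S^4B\otimes\det A$ would be the square of a quadratic form. This is impossible, as it defines a smooth quartic. Now apply Lemma~\ref{lem:large}.
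\end{proof}

The lower bound on the size of $\Sigma_3$ is topological.

\begin{lemma}
\label{lem:lower}
The real dimension of $S'(\cD)$ is at least 10.
\end{lemma}

\begin{proof}
Let $C$ be the plane quartic $y^3=x^4-1$ and let $\gamma$ be its automorphism $y\mapsto\zeta y$, where $\zeta=e^{2\pi i/3}$. The eigenvalues of $\gamma$ on the forms $dx/y^2$, $x\,dx/y^2$ and $dx/y$ are $\zeta$, $\zeta$ and $\zeta^2$. So $\gamma$ acts non-trivially on $(\det B)^2$.

Let $U$ be a small $\gamma$-invariant ball in the base of the universal deformation of $C$. We identify it with an open subset of $S'$. By (\ref{eqn:genus3}), $\det\nablabar\nu$ is a $\gamma$-invariant real analytic section of the line bundle over $U$ with fiber
$$
(\det S^2B)^2\otimes(\det A)^6\cong(\det B)^2.
$$
Trivialize this bundle by a holomorphic eigenvector of $\gamma$. Then $\det\nablabar\nu$ becomes a real analytic function $\Delta:U\to\C$ with $\Delta\circ\gamma=\zeta'\Delta$, where $\zeta'\neq1$.

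Suppose that the zero set of $\Delta$ has real codimension at least 3. Its complement in $U$ is then connected and simply connected, so $\Delta$ has a continuous logarithm $\ell$ there. The function $\ell\circ\gamma-\ell$ is a constant $k$ with $e^k=\zeta'$. Since $\gamma^3=1$, we have $3k=0$, which is a contradiction.
\end{proof}

By Lemmas~\ref{lem:cells} and \ref{lem:lower}, the set $S'(\cD)$ contains a connected real analytic submanifold $M$ with
$$
\dim_\R M=\dim_\R S'(\cD)\ge10.
$$
Let $Y$ be the smooth locus of its Zariski closure in $S'$ and set $d=\dim Y$. Then $d\ge5$. Replace $M$ by a connected open subset that lies in $Y$. By Lemmas~\ref{lem:proper} and \ref{lem:hypersurface}, we can apply Theorem~\ref{thm:dimension} with $c=1$. It gives
$$
10\le\dim_\R M\le2(d-1).
$$
So $d=6$ and $\dim_\R M=10$. This proves Theorem~\ref{thm:genus3}. \qed

\part{Higher genus}
\label{part:higher}

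\section{The codimension of $\cD$}

When $g\ge5$, Proposition~\ref{prop:rank1} is all that we need to know about critical vectors. In genus 4 we also have to control those of rank 2 and 3.

\begin{lemma}
\label{lem:genus4}
If $C$ is a non-hyperelliptic curve of genus 4, then $\dim X_2\le3$ and $\dim X_3\le6$.
\end{lemma}

\begin{proof}
Suppose that $v\in X_2$. Let $D$ be the base divisor of the pencil $\ker N$. By Lemma~\ref{lem:adjoint}, $v$ lies in the linear span of $D$ in the bicanonical space $\P(T_CS)$. Since $C$ is not hyperelliptic, $\deg D\le3$. The spans of the divisors of degree at most 2 sweep out a variety of dimension at most 3. If $\deg D=3$, then $h^0(D)=2$ by Riemann--Roch, so $D$ belongs to one of the at most two trigonal pencils of $C$. The planes spanned by such divisors also sweep out a variety of dimension at most 3. This proves the first bound.

For $\omega\neq0$, we have $N_v\omega=0$ if and only if $v$ annihilates the 4-dimensional subspace $\omega B$ of $H^0(\Omega_C^{\otimes2})$. The pairs $([\omega],[v])$ with this property form a $\P^4$-bundle over $\P(B)=\P^3$. So the locus of points of rank 3 in $\P(T_CS)$ is irreducible of dimension at most 7. Since $X_3$ is closed in it, it suffices to find one vector of rank 3 that is not critical.

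A general $\omega\in B$ has three simple zeros $p_1,p_2,p_3$ that impose independent conditions on $B$. Take $v$ as in (\ref{eqn:schiffer}), where, in the notation of Lemma~\ref{lem:schiffer}, $c_1w_1\neq c_2w_2$. It has rank 3. Choose $\sigma\in B$ with $s_3=0$ and $c_1s_1^2=-c_2s_2^2=1$. Then $\int\sigma\wedge N\sigma=0$, so $t=\omega\wedge\sigma\wedge N\sigma$ is primitive. It is killed by $N$, and
$$
I_v(t)=\kappa(c_1w_1-c_2w_2)/2\neq0.
$$
By Corollary~\ref{cor:critical}, $v$ is not critical.
\end{proof}

\begin{proposition}
\label{prop:codim}
If $C$ is a non-hyperelliptic curve of genus $g\ge4$, then $D_C$ has codimension at least $3g-3$ in $P_C$.
\end{proposition}

\begin{proof}
We use (\ref{eqn:codim}). The set $X_0$ is empty by Noether's Theorem, and $X_1$ is empty by Proposition~\ref{prop:rank1}. For $r\ge2$, Lemma~\ref{lem:rho} gives
$$
\rho(r)-\dim X_r\ge\rho(2)-(3g-4)=2(g-1)(g-2)-(3g-4).
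$$
This is at least $3g-3$ when $g\ge5$.

When $g=4$, the values of $\rho(r)$ for $r=2,3,4$ are $12$, $15$ and $20$. By Lemma~\ref{lem:genus4}, the corresponding sets $X_r$ have dimensions at most $3$, $6$ and $8$. The three differences are at least $9$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

Let $Y'$ be a positive dimensional irreducible component of the Zariski closure of $S(\cD)$ in $S$. Suppose that $Y'$ is Hodge generic and that $\nu$ is not torsion on it. Since $\nu$ vanishes on the hyperelliptic locus, the set $Y$ of smooth non-hyperelliptic points of $Y'$ is dense in $Y'$. By Lemma~\ref{lem:large}, $\nu|_Y$ has large monodromy. By Proposition~\ref{prop:codim}, $\cD$ meets each fiber of $\cP$ over $Y$ in codimension at least
$$
3g-3\ge\dim Y.
$$
Corollary~\ref{cor:not-dense} implies that $Y\cap S(\cD)$ is not Zariski dense in $Y$. This contradicts the choice of $Y'$ and proves the second assertion of the theorem.

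Finally, $S$ is Hodge generic and $\nu$ is not torsion on $S$. So the Zariski closure of $S(\cD)$ is a proper subvariety of $S$. Its image in $\cM_g$ is a proper closed subvariety, and $\nu$ has rank $3g-3$ at every point of the complement. \qed

\end{document}
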